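\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dig}{\operatorname{dig}}
\newcommand{\ex}{\operatorname{ex}}

\begin{document}

\title{\bf An Exponential Computational Barrier for High-Dimensional Covariate-Dependent Gaussian Graphical Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Motivated by tests for dynamic biological networks, we ask whether the eigenvalue conditions imposed on covariate-dependent Gaussian graphical models can be removed. With $p$ vertices and maximum degree $d$, exhaustive search needs no such condition and uses $O(d\log p)$ observations. We show that efficient procedures can need exponentially more. Assume that a planted label cover problem is subexponentially hard. Then, for $d$ a suitable power of $\log p$ and a constant $c>0$, no polynomial-time test based on $\exp(d^{c})$ observations can tell a static network from one in which a specified partial correlation changes by $4/5$. The same barrier holds for prediction in sparse linear regression with Gaussian design. Under a key-dependent form of the assumption, it also holds for selecting a static graph whose nonzero partial correlations all have magnitude at least $1/52$. The published lower bounds for regression and graph selection with unrestricted procedures are quadratic in $d$. We support both assumptions with an unconditional bound for low-degree polynomials.
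\end{abstract}

\noindent{\it Keywords:} Dynamic network analysis; Covariate-dependent GGM; Computational lower bound; Graph selection; Sparse linear regression.

\section{Introduction}

Gene and protein networks can change with time, genotype and treatment. A study of such a network usually begins with two questions: which edges are present, and does a given edge respond to the covariate? There are often far more variables than observations, and the variables may be strongly collinear. It is therefore important to know whether sparsity alone allows these questions to be answered by a procedure that can actually be run.

Gaussian graphical models (GGMs) are the standard framework for both questions. Efficient methods for a static graph include those of Meinshausen and B\"uhlmann (2006) and Ravikumar et al.\ (2011). Ren et al.\ (2015) and Xia et al.\ (2015) developed inference for single edges and for differences between networks. Zhang and Li (2023) let the edges depend linearly on covariates. Wang and Gao (2025) let the whole precision matrix do so, tested for dynamic structure when the dimension is fixed, and analyzed a penalized composite likelihood when it grows. All these guarantees use eigenvalue or incoherence conditions in addition to sparsity.

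Statistically, such conditions are unnecessary. Misra et al.\ (2020) recovered any graph of degree $d$ whose nonzero partial correlations have magnitude at least $\kappa$ from $O(\kappa^{-2}d\log p)$ observations, in time $p^{O(d)}$. Whether polynomial time suffices at a comparable sample size has been a central question since. Kelner et al.\ (2020) answered it positively for attractive and walk-summable models. On the negative side, Kelner et al.\ (2021) ruled out preconditioned Lasso methods. Zhang et al.\ (2014) and Gupte et al.\ (2024) proved hardness for regression procedures that must return a sparse vector. The closest results to ours are those of Kelner et al.\ (2024) and Buhai et al.\ (2024), who gave evidence that unrestricted efficient regression needs about $d^2$ observations. The former obtained the same bound for graph selection, and asked whether the true gap is much larger. Xie and Huang (2026) found polynomial gaps for testing a linear functional under bounded eigenvalues. These bounds leave room for an efficient general method with sample size polynomial in $d$ and $\log p$.

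In this paper, we show that the gap is exponential in a power of $d$, conditionally on the hardness of planted label cover. For $d$ polylogarithmic in $p$, every procedure needs either $\exp(d^c)$ observations or $\exp(d^c)$ operations. Thus sample sizes polynomial, or even quasi-polynomial, in $d$ and $\log p$ are out of reach of efficient methods. The proof builds a linear map that sends a sparse vector to a polynomially longer sparse vector while hiding the result. Its main feature is that it shortens the labels indexing the coordinates by only a constant factor. It can therefore be composed enough times to produce exponential growth.

Several ingredients come from cryptography. The interpolation step is the instance-hiding and private information retrieval scheme of Beaver and Feigenbaum (1990) and Chor et al.\ (1998). Reading modular shares of a small secret as integers is used by Boyle et al.\ (2019). The hybrid argument for composed generators follows Goldreich et al.\ (1986). Deriving hardness of learning from encryption or pseudorandomness goes back to Kearns and Valiant (1994); see also Daniely and Vardi (2021). Linear circuits were embedded in sparse GGMs by Kelner et al.\ (2021).

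Section~\ref{sec:2} states the model and the guarantee for exhaustive search. Section~\ref{sec:3} gives the construction and the lower bounds. Section~\ref{sec:4} examines the assumptions, and Section~\ref{sec:5} concludes. All proofs are in the supplementary materials that follow the references.

\section{Exhaustive Search for Covariate-Dependent Gaussian Graphical Models}\label{sec:2}

\subsection{Model Setup and Notations}

We observe independent vectors $Y_m\sim N_p(0,K(x_m)^{-1})$, $m=1,\dots,n$, at known covariate values $x_m\in[0,1]$. As in Wang and Gao (2025),
\begin{equation}\label{eq:model}
K(x)=(1-x)Q_0+xQ_1=Q_0+xP_1,
\end{equation}
where $Q_0$ and $Q_1$ are positive definite. Vertices $i\ne j$ are joined if $(Q_0)_{ij}$ or $(Q_1)_{ij}$ is nonzero. Let $\mathcal M(p,d)$ be the class of models whose graph has maximum degree at most $d$. The partial correlations are
\[
\rho_{ij}(x)=-K_{ij}(x)\big/\{K_{ii}(x)K_{jj}(x)\}^{1/2}.
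\]
We consider two problems.

\medskip\noindent\textbf{Testing for a dynamic edge.} Within $\mathcal M(p,d)$, test
\begin{equation}\label{eq:test}
H_0:P_1=0\qquad\text{versus}\qquad H_1:|\rho_{12}(1)-\rho_{12}(0)|\ge 4/5 .
\end{equation}
The risk of a test is its largest type I error plus its largest type II error.

\medskip\noindent\textbf{Graph selection.} Recover the graph of a model in $\mathcal M(p,d,\kappa)$. This is the subclass in which $P_1=0$ and every nonzero $\rho_{ij}$ has magnitude at least $\kappa$.

\medskip
A procedure has \emph{cost} $\mathcal C$ if it is a randomized Boolean circuit with at most $\mathcal C$ gates. Its input is the data, with each entry rounded down to a multiple of $2^{-\mathcal C}$ and clipped to $[-2^{\mathcal C},2^{\mathcal C}]$. The circuit may depend arbitrarily on $p,d,n$ and the $x_m$. A polynomial-time algorithm has polynomial cost. We write $[N]=\{1,\dots,N\}$.

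\subsection{Estimation Procedure}

Suppose that $n_0$ observations share the covariate value $x$. Fix vertices $i\ne j$. For each set $S$ of at most $2d$ other vertices, regress coordinates $i$ and $j$ on the coordinates in $S$. Let $\hat\Psi_S$ be the $2\times2$ matrix of residual cross-products divided by $n_0-|S|$. Choose $\hat S$ to minimize $\det\hat\Psi_S$, and let $\hat\rho_{ij}$ be the correlation coefficient of $\hat\Psi_{\hat S}$. This takes $n_0p^{O(d)}$ arithmetic operations.

\subsection{Theoretical Properties}

The following benchmark is a variant of the result of Misra et al.\ (2020). We include it to cover problem \eqref{eq:test}.

\begin{theorem}\label{thm:upper}
There is a universal constant $C$ with the following property. If $0<\kappa\le1$ and $n_0\ge C\kappa^{-2}d\log p$, then for every model in $\mathcal M(p,d)$,
\[
P\Big\{\max_{i\ne j}|\hat\rho_{ij}-\rho_{ij}(x)|\le\kappa\Big\}\ge1-1/p .
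\]
\end{theorem}

With half of the observations at $x=0$ and half at $x=1$, a sample of size $O(d\log p)$ therefore gives a test of \eqref{eq:test} with risk $O(1/p)$. The same order suffices for graph selection at any fixed $\kappa$.

\section{Computational Lower Bounds for Models with Large $p$}\label{sec:3}

\subsection{Planted Label Cover Formulation}

\begin{definition}
An instance has $N$ variables, $M$ constraints of arity $r$, a finite label set $\A$ and a finite abelian group $\Gamma$. Each constraint $e\in[M]$ has an independent, uniformly random tuple $(i(e,0),\dots,i(e,r-1))$ of distinct variables. It also has tables $h_{e,\tau}:\A\to\Gamma$, $\tau=0,\dots,r-1$. The tuples and tables are observed.

In a \emph{null} instance, all table entries are independent and uniform. In a \emph{planted} instance, we draw a uniform labeling $s\in\A^N$ and independent uniform masks $y_e\in\Gamma$, set
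\[
h_{e,\tau}(s_{i(e,\tau)})=y_e\qquad\text{for all }e,\tau,
\]
and draw all other entries independently and uniformly.
\end{definition}

\begin{definition}
The parameters are \emph{$\delta$-admissible} if
\[
M\le N^{1+\delta},\qquad 2\le r\le N^\delta,\qquad \max(N,|\Gamma|)\le|\A|^{\delta},\qquad \log_2|\A|\le N^\delta .
\]
\end{definition}

The \emph{advantage} of a circuit between two distributions is the absolute difference of its acceptance probabilities under them.

\subsection{Construction of the Networks}\label{sec:constr}

We first construct a rational $J\times F$ matrix $G$ and a vector $w\in\{0,1\}^F$ with fewer than $d$ ones. Here $J$ is much larger than $d$. The product $Gw$ can be prescribed, yet $G$ hides it. We then embed $G$ in a network. Section~\ref{sec:S1} gives the values of all parameters.

\medskip\noindent\textbf{One layer.} For $s\in\A^N$, let $\chi(s)\in\{0,1\}^{[N]\times\A}$ have ones exactly at the positions $(i,s_i)$. A layer is a matrix that maps $\chi(s)$ to $\chi(s')$, where $s'$ is a prescribed labeling of the $M$ constraints by shorter labels.

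Write a shorter label $\sigma$ in base $B$ as $\dig(\sigma)=(\sigma_1,\dots,\sigma_\nu)\in\{0,\dots,B-1\}^\nu$. Take $\Gamma=\mathbb Z_q^\nu$, represented by $\{0,\dots,q-1\}^\nu$. Put $D=\nu(B-1)$ and $r=D+1$. For $z\in\mathbb Z^\nu$, define
\begin{equation}\label{eq:psi}
\psi_\sigma(\tau,z)=\frac{(-1)^{D-\tau}}{\tau!\,(D-\tau)!}\prod_{c=1}^{\nu}\ \prod_{\substack{0\le b<B\\ b\ne\sigma_c}}\frac{z_c-b\tau}{\sigma_c-b}.
\end{equation}
Starting from a planted instance with labeling $s$, shift its tables to
\begin{equation}\label{eq:shift}
\tilde h_{e,\tau}(\cdot)=h_{e,\tau}(\cdot)+\tau\dig(s'_e)\pmod q .
\end{equation}
The layer matrix has rows $(e,\sigma)$ and columns $(i,\alpha)$ with $\alpha\in\A$. Its entry is $\psi_\sigma(\tau,\tilde h_{e,\tau}(\alpha))$ if $i=i(e,\tau)$ for some $\tau$, and zero otherwise. The planted entries of constraint $e$ form an arithmetic progression with difference $\dig(s'_e)$. Lemma~\ref{lem:layer} shows that the functions \eqref{eq:psi} recover the indicator of this difference.

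\medskip\noindent\textbf{Composition.} We use $T$ layers. Layer $t$ has $N_t$ variables with labels in $\A_t$, and $N_{t+1}$ constraints. Draw independent uniform labelings $s^{(t)}\in\A_t^{N_t}$ for $t\le T$. Put $J=N_{T+1}$ and $\A_{T+1}=\{0,\dots,J^4-1\}$, and let $s^{(T+1)}\in\A_{T+1}^J$ be a \emph{message}. Layer $t$ is planted with $s^{(t)}$ and shifted by $s^{(t+1)}$, and its matrix is $G_t$. We call the tuples and shifted tables of all layers a \emph{layered instance}.

Let $G_{T+1}$ have entry $\sigma/J^2$ in row $e$ and column $(e,\sigma)$, and zeros elsewhere. Set
\[
G=G_{T+1}G_T\cdots G_1,\qquad w=\chi(s^{(1)}),\qquad F=N_1|\A_1| .
\]
The matrix $G$ is a function of the tuples and tables alone, and with high probability $Gw=s^{(T+1)}/J^2$. Each layer raises the number of variables to a power of about $1+\delta$ and divides the label length by a constant. This is why $J$ can be exponential in a power of $N_1$.

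\medskip\noindent\textbf{The network.} By Lemma~\ref{lem:layer}, there is a fixed positive integer $\Lambda<2^J$ such that
\[
\Lambda G_{ej}=\sum_{b=0}^{J-1}2^b\,c_{(e,b),j},\qquad c_{(e,b),j}\in\{-1,0,1\}.
\]
Number the pairs $(e,b)$ as $k=1,\dots,J^2$, and put $\epsilon=2^{-2J}$. Below, $Z_1,\dots,Z_J$, $V_2$, $\xi$ and every occurrence of $\eta$ are independent standard normal variables. Define vertices $U_{k,j}$ and $W_{k,j}$, for $k\in[J^2]$ and $j\in[F]$, by
\begin{equation}\label{eq:grid}
\begin{aligned}
U_{(e,0),1}&=Z_e/\Lambda, & U_{(e,b),1}&=2U_{(e,b-1),1}+\epsilon\eta\quad(b\ge1),\\
U_{k,j}&=U_{k,j-1}+\epsilon\eta\quad(j\ge2),\qquad & W_{k,j}&=W_{k-1,j}+c_{k,j}U_{k,j}+\epsilon\eta,
\end{aligned}
\end{equation}
with $W_{0,j}=0$. In the \emph{short} network, put $X_j=W_{J^2,j}$. In the \emph{long} network, add the vertices
\begin{equation}\label{eq:chain}
X_{j,l}=X_{j,l-1}+2^l\epsilon\eta,\qquad l=1,\dots,2J,\qquad X_{j,0}=W_{J^2,j},
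\end{equation}
and put $X_j=X_{j,2J}$. Vertex 2 is $V_2$, and vertex 1 is
\begin{equation}\label{eq:apex}
V_1=\sum_{j=1}^Fw_jX_j+\beta V_2+\gamma^{-1/2}\xi,\qquad \beta\in\{0,1\},\quad \gamma\in[1/99,5].
\end{equation}
Independent standard normal vertices bring the total to $p$. The covariate enters only through $\gamma$.

\subsection{Theoretical Properties}

\begin{assumption}\label{ass:1}
There is $\delta\in(0,1/20]$ such that the following holds for all large $N$ and all $\delta$-admissible parameters. Every circuit of size at most $\exp(N^{2\delta})$ has advantage at most $N^{-\delta}$ between planted and null instances.
\end{assumption}

If the assumption holds for one $\delta$, it holds for every smaller one. We therefore take $1/\delta$ to be an integer. Define
\[
L=10/\delta^2,\qquad \lambda=L(1+\delta),\qquad \vartheta=\frac{\log(1+\delta/2)}{\log\lambda}\in(0,1).
\]
The results below are uniform, as $p\to\infty$, over the range
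\begin{equation}\label{eq:range}
(\log_2p)^{4/\delta}\le d\le p^{1/(8\lambda)},\qquad n\le n^*:=\exp\Big\{\tfrac12(\log d)^{1-\vartheta}(\log p)^{\vartheta}\Big\}.
\end{equation}

\begin{theorem}\label{thm:test}
Under Assumption~\ref{ass:1} and \eqref{eq:range}, for any covariate values $x_1,\dots,x_n$, every test of \eqref{eq:test} with cost at most $\exp(d^\delta)$ has risk at least $1-o(1)$.
\end{theorem}

Since $d^\delta\ge(\log_2p)^4$, the cost bound covers every polynomial-time algorithm. For $d=\lceil(\log_2p)^{4/\delta}\rceil$ and large $p$, we have
\[
n^*\ge\exp\big(d^{\vartheta\delta/4}\big),
\]
whereas Theorem~\ref{thm:upper} needs only $O(d^{1+\delta/4})$ observations. More generally, $n^*$ exceeds every power of $d\log p$ whenever $d=p^{o(1)}$ in the range \eqref{eq:range}.

\begin{corollary}\label{cor:reg}
Consider linear regression on $p-1$ jointly Gaussian predictors, with at most $d$ nonzero coefficients and Gaussian noise of unknown standard deviation $\sigma$. A procedure receives $n-1$ observations and the predictors of an $n$th. Under Assumption~\ref{ass:1} and \eqref{eq:range}, for large $p$, no procedure of cost at most $\exp(d^{\delta/2})$ estimates the conditional mean of the $n$th response within $2\sigma$, with probability at least $0.9$, in every such model.
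\end{corollary}

The networks used for Theorem~\ref{thm:test} contain very weak edges, which graph selection excludes. When every edge is strong, the noise of the neighbors of vertex 1 reaches $V_1$, and the message must mask a quantity that depends on $s^{(1)}$. We therefore use a key-dependent form of the assumption, in the sense of Black et al.\ (2002).

\begin{assumption}\label{ass:2}
There is $\delta\in(0,1/20]$ such that the following holds for all large $N$. Take at most $N^\delta$ independent planted instances, each $\delta$-admissible and with at least $N$ variables. Add to each table a group element that is an arbitrary fixed function of all the planted labelings. Then every circuit of size at most $\exp(N^{2\delta})$ has advantage at most $N^{-\delta}$ between these instances and independent null instances with the same parameters.
\end{assumption}

Again we may take $1/\delta$ to be an integer.

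\begin{theorem}\label{thm:select}
Under Assumption~\ref{ass:2} and \eqref{eq:range}, for every procedure of cost at most $\exp(d^\delta)$ there is a model in $\mathcal M(p,d,1/52)$ under which it decides the presence of the edge $\{1,2\}$ correctly with probability at most $1/2+o(1)$.
\end{theorem}

In particular, no such procedure recovers the graph with probability $2/3$ throughout $\mathcal M(p,d,1/52)$.

\section{Some Remarks on the Assumptions}\label{sec:4}

Assumptions~\ref{ass:1} and~\ref{ass:2} are conjectures. Random planted label cover was studied by Chlamt\'a\v{c} et al.\ (2017), and Applebaum et al.\ (2010) based cryptography on related planted non-expanding sets. We have not found our exact parameter range in the literature, and we know of no reduction to it from planted clique or from lattice problems.

The range leaves wide margins. Each variable lies on average in at most $N^{2\delta}$ constraints, while a table typically maps at least $N^{1/\delta-1}$ labels to a given value. The attacks of Lombardi and Vaikuntanathan (2017) and Barak et al.\ (2018) on generators with two blocks per output need about $N|\A|$ outputs, far more than we use. The next result excludes low-degree tests, in the framework of Hopkins (2018). Say that a function of the tables has \emph{degree at most $k$} if it is a sum of functions that each depend on at most $k$ entries.

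\begin{theorem}\label{thm:low}
Let $\delta\le1/20$ and let $N$ be large. In the setting of Assumption~\ref{ass:2}, with probability at least $1-N^{-1/4}$ over the tuples, every real function $f$ of the tables of degree at most $\sqrt N$ satisfies
\[
|E_{\rm planted}f-E_{\rm null}f|\le N^{-7}\{\operatorname{Var}_{\rm null}f\}^{1/2}.
\]
\end{theorem}

This theorem is unconditional. It covers the setting of Assumption~\ref{ass:1} by taking one instance and no shifts. It is evidence and not a proof of hardness, since low-degree predictions can fail (Buhai et al., 2025).

\section{Discussion}\label{sec:5}

Subject to the stated assumptions, sparsity alone does not allow efficient inference on a covariate-dependent network at any sample size close to the statistical one. Some further restriction, such as the eigenvalue conditions of Wang and Gao (2025) or the sign conditions of Kelner et al.\ (2020), is needed. The difficulty sits at a single vertex. Our proofs are unchanged if the procedure is also given $G$, which determines the joint law of all the other vertices.

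The results have limits. They are conditional, the exponent $\vartheta$ is small, and the hard networks are extremely ill-conditioned. They do not address bounded degree. Inverting the sample covariance matrices solves both problems once $n$ is a large constant multiple of $p$, and we do not know whether efficient procedures need $p^{\Omega(1)}$ observations when $d=p^{o(1)}$.

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
Applebaum, B., B. Barak, and A. Wigderson (2010). Public-key cryptography from different assumptions. \emph{STOC}.

Barak, B., Z. Brakerski, I. Komargodski, and P. Kothari (2018). Limits on low-degree pseudorandom generators. \emph{EUROCRYPT}.

Beaver, D. and J. Feigenbaum (1990). Hiding instances in multioracle queries. \emph{STACS}.

Black, J., P. Rogaway, and T. Shrimpton (2002). Encryption-scheme security in the presence of key-dependent messages. \emph{Selected Areas in Cryptography}.

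Boyle, E., L. Kohl, and P. Scholl (2019). Homomorphic secret sharing from lattices without FHE. \emph{EUROCRYPT}.

Buhai, R.-D., J. Ding, and S. Tiegel (2024). Computational-statistical gaps for improper learning in sparse linear regression. \emph{COLT}.

Buhai, R.-D., J.-T. Hsieh, A. Jain, and P. Kothari (2025). The quasi-polynomial low-degree conjecture is false. arXiv:2505.17360.

Chlamt\'a\v{c}, E., P. Manurangsi, D. Moshkovitz, and A. Vijayaraghavan (2017). Approximation algorithms for label cover and the log-density threshold. \emph{SODA}.

Chor, B., O. Goldreich, E. Kushilevitz, and M. Sudan (1998). Private information retrieval. \emph{Journal of the ACM} 45.

Daniely, A. and G. Vardi (2021). From local pseudorandom generators to hardness of learning. \emph{COLT}.

Davidson, K. and S. Szarek (2001). Local operator theory, random matrices and Banach spaces. \emph{Handbook of the Geometry of Banach Spaces}, Vol.~1.

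Goldreich, O., S. Goldwasser, and S. Micali (1986). How to construct random functions. \emph{Journal of the ACM} 33.

Gupte, A., N. Vafa, and V. Vaikuntanathan (2024). Sparse linear regression and lattice problems. arXiv:2402.14645.

Hopkins, S. (2018). \emph{Statistical Inference and the Sum of Squares Method}. Ph.D. thesis, Cornell University.

Kearns, M. and L. Valiant (1994). Cryptographic limitations on learning Boolean formulae and finite automata. \emph{Journal of the ACM} 41.

Kelner, J., F. Koehler, R. Meka, and A. Moitra (2020). Learning some popular Gaussian graphical models without condition number bounds. \emph{NeurIPS}.

Kelner, J., F. Koehler, R. Meka, and D. Rohatgi (2021). On the power of preconditioning in sparse linear regression. \emph{FOCS}.

Kelner, J., F. Koehler, R. Meka, and D. Rohatgi (2024). Lasso with latents: efficient estimation, covariate rescaling, and computational-statistical gaps. arXiv:2402.15409.

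Lombardi, A. and V. Vaikuntanathan (2017). Limits on the locality of pseudorandom generators and applications to indistinguishability obfuscation. \emph{TCC}.

Meinshausen, N. and P. B\"uhlmann (2006). High-dimensional graphs and variable selection with the lasso. \emph{Annals of Statistics} 34.

Misra, S., M. Vuffray, and A. Lokhov (2020). Information theoretic optimal learning of Gaussian graphical models. \emph{COLT}.

Ravikumar, P., M. Wainwright, G. Raskutti, and B. Yu (2011). High-dimensional covariance estimation by minimizing $\ell_1$-penalized log-determinant divergence. \emph{Electronic Journal of Statistics} 5.

Ren, Z., T. Sun, C.-H. Zhang, and H. Zhou (2015). Asymptotic normality and optimalities in estimation of large Gaussian graphical models. \emph{Annals of Statistics} 43.

Wang, J. and X. Gao (2025). High-dimensional covariate-dependent Gaussian graphical models. arXiv:2502.17684.

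Xia, Y., T. Cai, and T. T. Cai (2015). Testing differential networks with applications to the detection of gene-gene interactions. \emph{Biometrika} 102.

Xie, J. and D. Huang (2026). Linear functional testing with general loadings in sparse regression: separation rates and computational barriers. arXiv:2605.21360.

Zhang, J. and Y. Li (2023). High-dimensional Gaussian graphical regression models with covariates. \emph{Journal of the American Statistical Association} 118.

Zhang, Y., M. Wainwright, and M. Jordan (2014). Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. \emph{COLT}.
\endgroup

\clearpage
\begin{center}{\Large\bf Supplementary Materials}\end{center}
\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}

\section{Notations Used in Section~\ref{sec:constr}}\label{sec:S1}

Assume \eqref{eq:range} and let $p$ be large, so that $d$ is large too. Define
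\[
a_1=\lfloor\log_2(d-3)\rfloor,\qquad a_{t+1}=\lfloor(1+\delta)a_t\rfloor,\qquad N_t=2^{a_t}.
\]
Let $T$ be the largest integer with $8\lambda^Ta_1\le\log_2p$. The upper bound on $d$ gives $T\ge1$, and the lower bound gives $T\le\log_2\log_2p\le\log_2d$. For $t\le T+1$, put
\[
\ell_t=4L^{T+1-t}a_{T+1},\qquad \A_t=\{0,\dots,2^{\ell_t}-1\}.
\]
Thus $|\A_{T+1}|=J^4$, where $J=N_{T+1}$. Layer $t\le T$ uses
\[
b_t=\lfloor\delta a_t/3\rfloor,\quad B_t=2^{b_t},\quad \nu_t=\lceil\ell_{t+1}/b_t\rceil,\quad r_t=\nu_t(B_t-1)+1,\quad q_t=N_t^2,
\]
and $\Gamma_t=\mathbb Z_{q_t}^{\nu_t}$.

\section{Technical Lemmas}

\begin{lemma}\label{lem:par}
Every layer is $\delta$-admissible, and $\nu_tB_t\le N_t^\delta$. Moreover $n^*\le J/2$, $F\le2^J$ and $3J^2F\le p$.
\end{lemma}

\begin{proof}
Since $a_{T+1}\le(1+\delta)^Ta_1$, we have
\[
\ell_t\le\ell_1\le4\lambda^Ta_1\le\tfrac12\log_2p\le d^{\delta/4}\le N_1^{\delta/2}.
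\]
Hence $\nu_t\le N_t^{\delta/2}$ and $r_t\le\nu_tB_t\le N_t^\delta$. Clearly $r_t\ge2$ and $N_{t+1}\le N_t^{1+\delta}$. Using $b_t\ge\delta a_t/4$ and $a_t\le\ell_{t+1}$,
\[
a_t\le\log_2|\Gamma_t|=2a_t\nu_t\le8\ell_{t+1}/\delta+2a_t\le10\ell_{t+1}/\delta=\delta\ell_t .
\]
This proves admissibility.

Next, $a_{t+1}\ge(1+\delta/2)a_t=\lambda^\vartheta a_t$. The maximality of $T$ gives
\[
a_{T+1}\ge\lambda^{\vartheta T}a_1\ge(8\lambda)^{-\vartheta}a_1^{1-\vartheta}(\log_2p)^\vartheta .
\]
Here $(8\lambda)^\vartheta\le\lambda^{2\vartheta}=(1+\delta/2)^2\le1.06$ and $a_1\ge0.9\log_2d$. Therefore
\[
a_{T+1}-1\ge\tfrac12(\log_2d)^{1-\vartheta}(\log_2p)^\vartheta=\log_2n^*.
\]
Finally, $\log_2F=a_1+\ell_1\le J$. Since $3a_{T+1}\le\ell_1/2$, we also have $3J^2F\le3\cdot2^{3\ell_1/2}\le3p^{3/4}\le p$.
\end{proof}

\begin{lemma}\label{lem:layer}
(a) For any labelings and message, $Gw=s^{(T+1)}/J^2$ with probability at least $1-TN_1^{-1/2}$ over the masks.

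(b) There is a positive integer $\Lambda<2^J$, not depending on the tuples or tables, such that $\Lambda G$ always has integer entries of magnitude less than $2^J$.
\end{lemma}

\begin{proof}
(a) Consider one layer and drop its index. Let $y\in\mathbb Z^\nu$ and let $\sigma,\sigma'$ be labels. At $z=y+\tau\dig(\sigma')$, the double product in \eqref{eq:psi} is a polynomial in $\tau$ of degree at most $D$. Its coefficient of $\tau^D$ is
\[
\prod_{c=1}^\nu\prod_{b\ne\sigma_c}\frac{\sigma'_c-b}{\sigma_c-b}=1\{\sigma=\sigma'\}.
\]
For any polynomial $f$ of degree at most $D$, the coefficient of $\tau^D$ is the divided difference $\sum_{\tau=0}^D(-1)^{D-\tau}f(\tau)/\{\tau!(D-\tau)!\}$. Hence
\begin{equation}\label{eq:interp}
\sum_{\tau=0}^{D}\psi_\sigma\big(\tau,\,y+\tau\dig(\sigma')\big)=1\{\sigma=\sigma'\}.
\end{equation}
Suppose that every coordinate of every mask $y_e$ is less than $q-rB$. Then no reduction modulo $q$ occurs at the planted entries, so
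\[
\tilde h_{e,\tau}(s_{i(e,\tau)})=y_e+\tau\dig(s'_e)\quad\text{in }\mathbb Z^\nu .
\]
By \eqref{eq:interp}, the layer maps $\chi(s)$ to $\chi(s')$. The condition on the masks fails with probability at most $M\nu rB/q\le N^{3\delta-1}\le N^{-1/2}$. A union bound over the layers proves (a).

(b) In layer $t$, the denominator of \eqref{eq:psi} divides $\Lambda_t=D!\,\{(B-1)!\}^\nu$, and $\Lambda_t\le(DB)^D\le N_t^{r_t}$. Also $|z_c-b\tau|\le q_t$, so $|\psi_\sigma|\le N_t^{2r_t}$. Thus $\Lambda_tG_t$ has integer entries of magnitude at most $2^{3a_tr_t}$.

Put $\Lambda=J^2\prod_{t\le T}\Lambda_t$. Then $\Lambda G$ is an integer matrix. The binary logarithms of $\Lambda$ and of the magnitudes of the nonzero entries of $\Lambda G$ are at most
\[
4a_{T+1}+\sum_{t\le T}(3a_tr_t+a_{t+1}+\ell_{t+1})=O(J^\delta\log^2J)<J .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:hybrid}
Under Assumption~\ref{ass:1}, fix any message. Every circuit of size at most $\exp(N_1^{2\delta})/2$ has advantage at most $TN_1^{-\delta}=o(1)$ between a layered instance and $T$ independent null instances.
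\end{lemma}

\begin{proof}
Let $\mathcal H_t$ be the distribution in which layers $1,\dots,t$ are null and the remaining layers are as in the layered instance. We compare $\mathcal H_{t-1}$ with $\mathcal H_t$.

Condition on the other layers and on $s^{(t+1)}$. Their joint law is the same in both distributions and does not involve $s^{(t)}$, because layer $t-1$, if it exists, is null. Given an instance with the parameters of layer $t$, apply the shift \eqref{eq:shift} and insert the result as layer $t$. A planted instance produces the conditional law under $\mathcal H_{t-1}$. A null instance produces the conditional law under $\mathcal H_t$, since shifted uniform tables are uniform.

The shift needs $p^{O(1)}\le\exp(N_1^{2\delta})/2$ gates. By Lemma~\ref{lem:par} and Assumption~\ref{ass:1}, the conditional advantage is at most $N_t^{-\delta}$. Average over the conditioning and sum over $t$.
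\end{proof}

\begin{lemma}\label{lem:net}
For any tuples, tables and labeling $s^{(1)}$, the networks of Section~\ref{sec:constr} have the following properties.

(a) They fit in $p$ vertices and have maximum degree at most $d$.

(b) The precision matrix is positive definite and affine in $\gamma$. If $\beta=1$, then $\rho_{12}=\{\gamma/(1+\gamma)\}^{1/2}$. If $\beta=0$, then $\rho_{12}=0$.

(c) We have $X_j=(G^TZ)_j+R_j+\zeta_j$. Here $R_j$ is a centered linear function of the variables $\eta$ in \eqref{eq:grid}, with standard deviation at most $3J^22^{-J}$. In the short network $\zeta_j=0$. In the long network the $\zeta_j$ are independent $N(0,v_0)$ variables with $v_0\le4/3$, and they are fixed functions of the variables $\eta$ in \eqref{eq:chain}.

(d) In the long network with $\gamma=1$, every nonzero partial correlation has magnitude at least $1/52$.
\end{lemma}

\begin{proof}
Each vertex $u$ is a linear combination of earlier vertices, its parents, plus independent noise of some standard deviation $\varsigma_u>0$. Let $g_u$ be the vector with entry $1$ at $u$ and minus the corresponding coefficient at each parent. Then
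\begin{equation}\label{eq:K}
K=\sum_u\varsigma_u^{-2}g_ug_u^T .
\end{equation}
This matrix is positive definite, because the $g_u$ form a triangular basis. Inspection of \eqref{eq:grid}--\eqref{eq:apex} shows that each vertex has at most three children. It also shows that two distinct vertices appear together in at most one equation.

(a) There are at most $2J^2F+2JF+2\le3J^2F\le p$ vertices before padding. Every equation except \eqref{eq:apex} involves at most three vertices, so a vertex outside \eqref{eq:apex} has degree at most $8$. Equation \eqref{eq:apex} involves at most $N_1+2$ vertices, each of which has at most two further neighbors. Their degrees are therefore at most $N_1+3\le d$.

(b) Only the term $\gamma g_1g_1^T$ in \eqref{eq:K} depends on $\gamma$. Also $K_{11}=\gamma$, $K_{12}=-\beta\gamma$ and $K_{22}=1+\beta\gamma$.

(c) The standard deviation of $U_{(e,b),j}-2^bZ_e/\Lambda$ is at most $(2^J+F)\epsilon\le2^{J+1}\epsilon$. Summing over the $J^2$ rows gives $W_{J^2,j}=(G^TZ)_j+R_j$, where $R_j$ has standard deviation at most $J^2(2^{J+1}+1)\epsilon\le3J^22^{-J}$. The noise added in \eqref{eq:chain} has variance $\sum_{l=1}^{2J}4^l\epsilon^2\le4/3$.

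(d) Assign the scale $\mu_u=\epsilon$ to the vertices in \eqref{eq:grid}, the scale $2^l\epsilon$ to $X_{j,l}$, and the scale $1$ to the others. Then $\varsigma_u\ge\mu_u$, with equality whenever $u$ has a parent. The scale of a child is one or two times that of each parent, and nonzero coefficients have magnitude $1$ or $2$. By \eqref{eq:K},
\[
K_{uu}\le(1+3\cdot4)\mu_u^{-2}=13\mu_u^{-2}.
\]
If $u\ne u'$ and $K_{uu'}\ne0$, exactly one equation contributes to this entry, say that of $u''$. Then $|K_{uu'}|\ge\mu_{u''}^{-2}\ge1/(4\mu_u\mu_{u'})$. Hence $|\rho_{uu'}|\ge1/52$.
\end{proof}

Let $\Pi$ be the law of $(G,w)$ when the message is uniform and independent of the labelings. The next lemma is the core of the reduction.

\begin{lemma}\label{lem:sim}
Consider either the short network under Assumption~\ref{ass:1} or the long network under Assumption~\ref{ass:2}. Let $\phi$ be a procedure of cost at most $\exp(d^\delta)$ with output in $\{0,1\}$. There is a number $\pi$ with the following property. Fix any $\beta\in\{0,1\}$ and $\gamma_1,\dots,\gamma_n\in[1/99,5]$. Draw $(G,w)$ from $\Pi$, and then draw $n$ independent observations from the network, using $\gamma_m$ for the $m$th. Then $P(\phi=1)=\pi+o(1)$, uniformly in $\phi$, $\beta$ and the $\gamma_m$.
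\end{lemma}

\begin{proof}
From now on $Z$ is the $n\times J$ matrix of the variables $Z_e$ over the $n$ observations. Likewise $V_2$, $\xi$, $R_j$ and $\zeta_j$ are vectors in $\mathbb R^n$. Let $v$ be an independent uniform point of $[0,J^2)^J$. Let $\Omega$ consist of $v$ and all the Gaussian variables.

\textbf{Step 1: Synthetic data.} Given any tuples and tables, compute $G$ and generate all vertices other than vertex 1 from their equations. Use $Zv$ as the column of vertex 1. These \emph{synthetic data} depend only on $\Omega$ and the tuples and tables. They do not otherwise involve $w$, $\beta$ or the $\gamma_m$.

\textbf{Step 2: Choice of the message.} Draw $s^{(1)},\dots,s^{(T)}$, and define $\omega\in\mathbb R^n$ by
\[
\omega_m=\sum_jw_j\zeta_{j,m}+\beta V_{2,m}+\gamma_m^{-1/2}\xi_m .
\]
Put $Z^+=Z^T(ZZ^T)^{-1}$ and, coordinatewise,
\[
\bar u=(v-Z^+\omega)\bmod J^2,\qquad s^{(T+1)}=\lfloor J^2\bar u\rfloor,\qquad u=s^{(T+1)}/J^2 .
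\]
Generate the layered instance with this message, using fresh randomness for the tuples, masks and other table entries.

Given the Gaussian variables and the labelings, $\bar u$ is uniform on $[0,J^2)^J$, because $v$ is. Let $\Xi$ consist of the labelings, $\bar u$, the masks and the layered instance. It follows that $\Xi$ is independent of all the Gaussian variables, and that $(G,w)$ has law $\Pi$.

\textbf{Step 3: The synthetic data are close to genuine data.} The vector $\omega$ is independent of $Z$, and $E\|\omega\|_2^2\le2nN_1\le J^2$. Since $n\le J/2$, the mean of the inverse Wishart law is $E(ZZ^T)^{-1}=I/(J-n-1)\preceq4I/J$. Hence
\[
E\|Z^+\omega\|_1\le\big(J\,E\|Z^+\omega\|_2^2\big)^{1/2}\le2J .
\]
The vector $\bar u$ is uniform and independent of $Z^+\omega$. Therefore $\bar u+Z^+\omega$ leaves $[0,J^2)^J$ with probability at most $E\|Z^+\omega\|_1/J^2\le2/J$. Outside this event $v=\bar u+Z^+\omega$, so the synthetic column of vertex 1 equals
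\begin{equation}\label{eq:syn}
Z\bar u+\omega .
\end{equation}

By Lemma~\ref{lem:layer}(a), $Gw=u$ except on an event of probability $o(1)$ that is determined by $\Xi$. When $Gw=u$, Lemma~\ref{lem:net}(c) shows that the genuine column \eqref{eq:apex} equals
\begin{equation}\label{eq:gen}
Zu+\sum_jw_jR_j+\omega .
\end{equation}
Condition on $\Xi$ and on all Gaussian variables except $\xi$. This fixes all the other columns. The vectors \eqref{eq:syn} and \eqref{eq:gen} are then Gaussian with the same covariance $\operatorname{diag}(1/\gamma_m)\succeq I/5$. Their total variation distance is at most $\sqrt5/2$ times the Euclidean distance between their means. Since $\|\bar u-u\|_2^2\le J^{-3}$, the expectation of that distance satisfies
\[
E\Big\|Z(\bar u-u)-\sum_jw_jR_j\Big\|_2\le\sqrt n\,\big(J^{-3/2}+3N_1J^22^{-J}\big)=o(1).
\]
Thus the synthetic data are within total variation distance $o(1)$ of the data described in the lemma.

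\textbf{Step 4: A circuit for the synthetic data.} Put $\mathcal C=\lfloor\exp(d^\delta)\rfloor$, and note that $J\le p=o(\mathcal C)$. Fix $\Omega$ and the random bits of $\phi$. Hard-wire $Zv$ and the noise terms of all vertices other than vertex 1, rounded to $3\mathcal C$ binary places and clipped at $\pm2^{\mathcal C}$.

From the tuples and tables, a circuit of size $(p\,\mathcal C)^{O(1)}$ computes $\Lambda G$, evaluates the equations, rounds the results and applies $\phi$. Its size is $\exp\{O(d^\delta)\}\le\exp(N_1^{2\delta})/2$. Let $\pi$ be its acceptance probability on $T$ null instances, averaged over $\Omega$ and the random bits. This number does not depend on $\beta$ or the $\gamma_m$.

Each of the vertices other than vertex 1 is a combination of at most $p$ noise terms, with integer coefficients of magnitude at most $2^{2J}$. With probability $1-o(1)$ no clipping occurs, and then every computed entry is within $2^{-2\mathcal C}$ of the exact synthetic one. Given $(G,w)$, each genuine entry is normal with standard deviation at least $\epsilon\ge2^{-\mathcal C}$. It therefore lies within $2^{-2\mathcal C}$ of a multiple of $2^{-\mathcal C}$ with probability $O(2^{-\mathcal C})$. By a union bound and Step 3, the circuit supplies $\phi$ with the correctly rounded synthetic data with probability $1-o(1)$. Hence its acceptance probability on the layered instance of Step 2 is $P(\phi=1)+o(1)$.

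\textbf{Step 5: Indistinguishability.} Keep $\Omega$ and the random bits fixed. In the short network $\zeta_j=0$, so the message is a fixed string, and Lemma~\ref{lem:hybrid} applies. In the long network the message is a fixed function of $s^{(1)}$. All shifts \eqref{eq:shift} are then fixed functions of the planted labelings, and Assumption~\ref{ass:2} applies with $N=N_1$, since $T\le N_1^\delta$. In both cases the circuit has advantage $o(1)$, uniformly in $\Omega$ and the random bits. Averaging gives $P(\phi=1)=\pi+o(1)$.
\end{proof}

\section{Proofs of Theorems}

\noindent\textbf{Proof of Theorem~\ref{thm:upper}}
\begin{proof}
Let $\Psi_S$ be the conditional covariance matrix of coordinates $i,j$ given those in $S$. Let $\Psi_*$ be their conditional covariance matrix given all other coordinates. Then $\Psi_S\succeq\Psi_*$, with equality when $S$ consists of the other neighbors of $i$ and $j$. The correlation coefficient of $\Psi_*$ is $\rho_{ij}(x)$.

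The matrix $(n_0-|S|)\hat\Psi_S$ is Wishart with scale $\Psi_S$ and $n_0-|S|$ degrees of freedom. The singular values of a $k\times2$ standard Gaussian matrix lie within $\sqrt2+t$ of $\sqrt k$ with probability at least $1-2e^{-t^2/2}$ (Davidson and Szarek, 2001). Take $t^2=2(2d+5)\log p$ and a union bound over at most $p^{2d+3}$ choices of $(i,j,S)$. For $C$ large and $\varepsilon=\kappa/20$, with probability at least $1-1/p$,
\[
e^{-\varepsilon}\Psi_S\preceq\hat\Psi_S\preceq e^{\varepsilon}\Psi_S\qquad\text{for all }i,j,S .
\]
On this event $\det\Psi_{\hat S}\le e^{4\varepsilon}\det\Psi_*$. Together with $\Psi_{\hat S}\succeq\Psi_*$, this gives $\Psi_{\hat S}\preceq e^{4\varepsilon}\Psi_*$. Hence
\[
\Psi_*\preceq e^{\varepsilon}\hat\Psi_{\hat S}\preceq e^{6\varepsilon}\Psi_* .
\]
Rescale the two coordinates so that $\Psi_*$ has unit diagonal. The entries of $e^\varepsilon\hat\Psi_{\hat S}-\Psi_*$ then have magnitude at most $e^{6\varepsilon}-1$, and its diagonal is nonnegative. The two correlation coefficients therefore differ by at most $2(e^{6\varepsilon}-1)\le\kappa$.
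\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:test}}
\begin{proof}
Use the short network with $\beta=1$. For the null hypothesis take $\gamma(x)=1/99$. For the alternative take $\gamma(x)=(1-x)/99+5x$. By Lemma~\ref{lem:net}(a,b), both choices give models of the form \eqref{eq:model} in $\mathcal M(p,d)$, for every $(G,w)$. The first has $P_1=0$. The second has
\[
\rho_{12}(1)-\rho_{12}(0)=\sqrt{5/6}-1/10>4/5 .
\]
Apply Lemma~\ref{lem:sim} with $\gamma_m=\gamma(x_m)$. Averaged over $\Pi$, the type I error is $\pi+o(1)$ and the type II error is $1-\pi+o(1)$. The risk is at least their sum.
\end{proof}

\noindent\textbf{Proof of Corollary~\ref{cor:reg}}
\begin{proof}
Use the short network with $\beta=1$ and constant $\gamma$, and take vertex 1 as the response. By \eqref{eq:apex}, its regression on the other vertices has $N_1+1\le d$ nonzero coefficients, and $\sigma=\gamma^{-1/2}$.

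Suppose that the stated procedure exists. Let $\phi=1$ when its output is within $2$ of the rounded $n$th response. This test has cost at most $\exp(d^\delta)$. If $\gamma=5$, then $2\sigma<0.9$ and the noise has magnitude at most $1$ with probability greater than $0.97$. Hence $P(\phi=1)\ge0.87-o(1)$. If $\gamma=1/99$, the $n$th noise term is independent of the output, so
\[
P(\phi=1)\le4.2/\sqrt{198\pi_0}+o(1)<0.17+o(1),
\]
where $\pi_0=3.14\ldots$ is the circle constant. These two bounds contradict Lemma~\ref{lem:sim}.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:select}}
\begin{proof}
Use the long network with $\gamma=1$. By Lemma~\ref{lem:net}, it belongs to $\mathcal M(p,d,1/52)$ for every $(G,w)$ and both values of $\beta$. The edge $\{1,2\}$ is present exactly when $\beta=1$. By Lemma~\ref{lem:sim}, the procedure reports this edge with probability $\pi+o(1)$ under either value of $\beta$, averaged over $\Pi$. For a uniformly random $\beta$, its average success probability is therefore $1/2+o(1)$. Some model in the class has success probability at most this average.
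\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:low}}
\begin{proof}
\textbf{Step 1: Expansion.} Consider one instance, with $N'\ge N$ variables. For a set $S$ of variables, define
\[
\ex(S)=\sum_e(|e\cap S|-1)_+,
\]
where a constraint $e$ is identified with its set of variables. Let $|S|=j\le\sqrt{N'}$ and $z=N'^{1/3}$. We have $P(|e\cap S|\ge k)\le(rj/N')^k$ and $zrj/N'\le1/2$. By independence of the tuples,
\[
Ez^{\ex(S)}\le\{1+2z(rj/N')^2\}^M\le\exp\big(2jN'^{\,3\delta-1/6}\big)\le e^j .
\]
Markov's inequality and a union bound show that $\ex(S)\le4|S|$ for all such $S$, except with probability
\[
\sum_{j\ge1}N'^je^jz^{-4j}\le6N'^{-1/3}.
\]
There are at most $N^\delta$ instances, so this holds in all of them with probability at least $1-N^{-1/4}$. Fix such tuples.

\textbf{Step 2: Fourier expansion.} Index the instances by $t$. Under the null law, an orthonormal basis is given by the products $\varphi$ of one group character for each table entry. Call an entry \emph{active} for $\varphi$ if its character is nontrivial. Functions of degree at most $\sqrt N$ are spanned by the products with at most $\sqrt N$ active entries. Let $S_t$ be the set of variables of instance $t$ whose tables contain an active entry.

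Condition on the labelings, which fixes the shifts. The planted expectation of $\varphi$ is zero unless two conditions hold.
\begin{itemize}
\item Every active entry is at the planted label of its variable. Otherwise that entry is independent and uniform.
\item Within each constraint, the characters multiply to the trivial character. Otherwise the uniform mask averages $\varphi$ to zero.
\end{itemize}
When both hold, the conditional expectation has modulus one. It follows that
\[
|E_{\rm planted}\varphi|\le\prod_t|\A_t|^{-|S_t|}.
\]
For given sets $S_t$, the two conditions leave at most $\prod_t|\A_t|^{|S_t|}|\Gamma_t|^{\ex(S_t)}$ products with nonzero expectation.

Admissibility gives $N_t|\Gamma_t|^4/|\A_t|\le|\A_t|^{-3/4}\le N^{-15}$. Summing over the nonconstant products with at most $\sqrt N$ active entries,
\[
\sum_{\varphi}|E_{\rm planted}\varphi|^2\le\prod_t\Big\{1+\sum_{j\ge1}\big(N_t|\Gamma_t|^4/|\A_t|\big)^j\Big\}-1\le N^{-14}.
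\]
The Cauchy--Schwarz inequality and Parseval's identity complete the proof.
\end{proof}

\end{document}
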